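\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\title{Non-noetherian twisted commutative algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\kk}{{\Bbbk}}
\newcommand{\E}{{\mathcal{E}}}
\newcommand{\F}{{\mathcal{F}}}
\newcommand{\I}{{\mathcal{I}}}
\newcommand{\K}{{\mathcal{K}}}
\newcommand{\V}{{\mathcal{V}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\qq}{{\mathfrak{q}}}
\newcommand{\FIM}{\mathrm{FIM}^+}

\newtheorem{thm-intro}{Theorem}
\newtheorem{cor-intro}[thm-intro]{Corollary}
\newtheorem{qu-intro}[thm-intro]{Question}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lm}[theo]{Lemma}
\newtheorem{prdef}[theo]{Proposition and definition}
\theoremstyle{definition}
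\newtheorem{def-intro}[thm-intro]{Definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\newtheorem{conv}[theo]{Convention}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\begin{document}
\maketitle

\noindent\textit{Abstract:} Hilbert's basis theorem fails for twisted commutative algebras over every field of positive characteristic, already for free algebras on one generator. In characteristic $3$, the category of $\FIM$-modules, which is locally noetherian in characteristic $0$, is not locally noetherian. We give applications to algebras in the category $\F$ of functors between vector spaces and to unstable algebras.

\bigskip
\noindent\textit{Résumé :} Le théorème de la base de Hilbert est faux pour les algèbres commutatives tordues sur tout corps de caractéristique positive. En caractéristique $3$, la catégorie des $\FIM$-modules n'est pas localement noethérienne. Nous en tirons des conséquences pour les algèbres de la catégorie $\F$ et pour les algèbres instables.

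\bigskip
\noindent\textit{Mathematics subject classification:} 18A25, 16P40. Secondary: 13A50, 20C30, 20G10, 55S10.

\bigskip
\noindent\textit{Keywords:} Functor categories, noetherianity, twisted commutative algebras, modular representations, rational cohomology.

\tableofcontents

\section*{Introduction}

The artinian conjecture of Lannes and Schwartz asserts that the category $\F(\kk)$ of functors between vector spaces over a finite field is locally noetherian. It motivates Djament's memoir \cite{Dja}, which approaches $\F(\kk)$ through modules and comodules over algebras and coalgebras in $\F(\kk)$. The memoir also raises (§\,1) the question of local noetherianity for other functor categories whose source has finite sets of morphisms. Putman and Sam \cite{PS} and Sam and Snowden \cite{SS2} have since proved the artinian conjecture, by combinatorial arguments valid over any noetherian ring. This article concerns the natural next statement, the analogue of Hilbert's basis theorem. We show that it is false in every positive characteristic.

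\medskip

Throughout, $\kk$ is a field of characteristic $p>0$. When $\kk=\mathbb{F}_p$, the successive quotients of the polynomial filtration of $\F(\kk)$ are the categories of representations of the symmetric groups $\Sigma_n$, and the tensor product of $\F(\kk)$ becomes the induction product. The commutative algebras for this product are the {\em twisted commutative algebras}. Such an algebra is called {\em noetherian} if all its finitely generated modules are noetherian. The following is a central question of representation stability (see \cite{SS1}, \cite{NSS1}). It is most often asked in characteristic $0$, but it makes sense over any noetherian ring.

\begin{qu-intro}[Sam--Snowden]\label{qu}
Is every finitely generated twisted commutative algebra noetherian?
\end{qu-intro}

For algebras generated in arity $1$ the answer is positive over any noetherian ring (\cite{Sno}, \cite{CEFN}, \cite{SS2}). In characteristic $0$, Nagpal, Sam and Snowden treated the basic algebras generated in arity $2$ (\cite{NSS1}, \cite{NSS2}). Set-theoretic versions hold in all arities and all characteristics: they are due to Draisma \cite{Dra} and, in the category $\F(\kk)$, to Blatter, Draisma and Rupniewski \cite{BDR}.

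The closest negative result is due to Ganapathy \cite{Gan}. In characteristic $2$, he constructs an infinite ascending chain of $GL_\infty$-stable ideals in the coordinate ring of skew-symmetric matrices. His generators are not multilinear, so his chain does not answer Question~\ref{qu}. To our knowledge, no counterexample to that question was known over any noetherian ring.

\medskip

Modules over a free algebra form a functor category of the kind considered by Djament.

\begin{def-intro}
For $d\geq 1$, let $\I_d$ be the following category. Its objects are the finite sets. A morphism is an injection, together with a partition of the complement of its image into blocks of size $d$ and a total order on each block.
\end{def-intro}

The category $\mathbf{Fct}(\I_d,\E_\kk)$ of functors from $\I_d$ to $\kk$-vector spaces is the category of modules over the free twisted commutative algebra $A_d$ on one generator of arity $d$. For $d=1$ these are the FI-modules. Put $d(p)=2p$ if $p$ is odd, and $d(2)=8$.

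\begin{thm-intro}\label{thA}
If $d\geq d(p)$, the category $\mathbf{Fct}(\I_d,\E_\kk)$ is not locally noetherian. Thus Question~\ref{qu} has a negative answer over every field of positive characteristic.
\end{thm-intro}

Our second theorem concerns arity $2$. An {\em $\FIM$-module} is a module over the twisted skew-commutative algebra $\Lambda^*(S^2)$, which is freely generated by one odd symmetric element of arity $2$. These modules form a locally noetherian category in characteristic $0$ \cite{NSS2}. That theorem is a key input to the secondary representation stability theorem of Miller and Wilson for configuration spaces \cite{MW}. It does not extend to all fields.

\begin{thm-intro}\label{thB}
Suppose that $p=3$.
\begin{enumerate}
\item The category of $\FIM$-modules over $\kk$ is not locally noetherian.
\item The category $\mathbf{Fct}(\I_d,\E_\kk)$ is not locally noetherian for any $d\geq 3$.
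\end{enumerate}
\end{thm-intro}

In particular, local noetherianity fails over $\mathbb{Z}$ for $\FIM$ and for all $\I_d$ with $d\geq 3$. So no argument independent of the coefficient ring, such as the Gröbner method of \cite{SS2}, can apply to these categories.

Theorem~\ref{thA} has the following consequences, in which $d\geq d(p)$.

\begin{cor-intro}\label{corC}
The free twisted commutative algebra on two generators of arity $d$ has an infinite strictly increasing chain of ideals. Its quotients have continuum many distinct Hilbert series, so some of these series are not D-finite.
\end{cor-intro}

\begin{cor-intro}\label{corD}
\begin{enumerate}
\item The algebra $V\mapsto S^*(V^{\otimes d}\oplus V^{\otimes d})$ has an infinite strictly increasing chain of ideals, both in $\F(\kk)$ and among strict polynomial functors.
\item The mod $p$ cohomology of some finite product of Eilenberg--Mac Lane spaces $K(\mathbb{Z}/p,n)$ has an infinite strictly increasing chain of ideals stable under the Steenrod algebra.
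\end{enumerate}
\end{cor-intro}

Two observations underlie the proofs. First, an odd differential on an algebra is linear over its cycles, and a large part of the algebra can be finitely generated over a single cycle. Second, passing to invariants under the additive group $\mathbb{G}_a$ brings the ring $H^*(\mathbb{G}_a,\kk)$ into the cohomology of the differential, and this ring is infinite-dimensional in characteristic $p$.

Several ingredients have a history. Taking the cohomology of a square-zero odd operator is the Duflo--Serganova construction \cite{DS}. The cohomology of $\mathbb{G}_a$ already occurs in Akin's computation of extensions between symmetric and exterior powers \cite{Aki}. Coulembier, Etingof, Kleshchev and Ostrik \cite{CEKO} showed that supergroups have unexpected tensor invariants in characteristic $p$, and the module used for Theorem~\ref{thB} consists of invariants of this kind.

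Our method says nothing about Question~\ref{qu} in characteristic $0$, where $H^*(\mathbb{G}_a,\kk)$ has dimension $2$. We also leave undecided the case of $\I_2$, and that of $\FIM$ for $p\neq 3$.

\paragraph*{Organization of the article} Section~\ref{s1} recalls the language of twisted algebras. Section~\ref{s2} gives a cohomological obstruction to finite generation. Theorems~\ref{thA} and~\ref{thB} are proved in Sections~\ref{s3} and~\ref{s4}, which are independent of each other. The last part derives the corollaries. The appendix states the classical results on $\mathbb{G}_a$ and $SL_2$ that we use.

\subsection*{Notations and conventions}
\begin{enumerate}
\item A {\em species} is a functor $M$ from finite sets and bijections to $\kk$-vector spaces. We write $M(n)$ for $M(\{1,\dots,n\})$. An element of $M(S)$ has {\em arity} $|S|$.
\item The word {\em degree} is reserved for cohomological degree. The parity of an element of a complex is that of its degree.
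\item Algebraic groups are group schemes, and their representations and cohomology are rational. We write $U=\mathbb{G}_a={\rm Spec}\,\kk[t]$ and $H^*(U)=H^*(U,\kk)$.
\item A {\em weighted $U$-module} is a $U$-module with a grading, called {\em weight}, for which the coaction is homogeneous when $t$ has weight $1$. Its cohomology is graded by weight. A subscript $m$ denotes the part of weight $m$.
\item The weighted $U$-module $W$ has basis $x,y$, of weights $1$ and $0$, and action $x\mapsto x+ty$, $y\mapsto y$.
\end{enumerate}

\part{Preliminaries}

\section{Reminders on twisted algebras}\label{s1}

A {\em twisted algebra} is a species $A$ with natural, associative and unital products $A(I)\otimes A(J)\to A(I\sqcup J)$. It is {\em commutative} if $ab=ba$ in $A(I\sqcup J)$. It is {\em supercommutative} if it is $\mathbb{Z}/2$-graded and this identity holds with the Koszul sign. Modules and ideals are defined in the usual way. Generation always allows relabelling, that is, the action of bijections.

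An $A_d$-module is thus a species $M$ with natural maps
$$g_{i_1\dots i_d} : M(S)\to M(S\sqcup\{i_1,\dots,i_d\})$$
which commute with each other. An $\FIM$-module is a species with natural maps $w_{ij}=w_{ji} : M(S)\to M(S\sqcup\{i,j\})$ which anticommute. To show that one of these categories is not locally noetherian, it suffices to find a finitely generated module with a submodule that is not finitely generated.

\paragraph*{Tensor algebras} Let $E$ be a finite-dimensional super vector space with a homogeneous basis. The species $T(E) : S\mapsto E^{\otimes S}$ is a twisted supercommutative algebra. We write its elements as polynomials in supercommuting variables $e_i$, where $e$ runs over the basis and each index $i\in S$ occurs exactly once in each monomial. The product is that of polynomials on disjoint sets of indices.

\begin{nota}
If $M$ and $N$ are subspecies of $T(E)$, then $MN$ is the subspecies spanned by the products of their elements. For homogeneous $a\in T(E)$, let $[a]$ be the subspecies spanned by the relabellings of $a$. We abbreviate $[a]^k[b]^l$ to $[a^kb^l]$. When the labelling is irrelevant, $a^kb^l$ denotes a product of copies of $a$ and $b$ on disjoint sets.
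\end{nota}

\begin{defi}
An {\em $a$-module} is a subspecies $M$ of $T(E)$ such that $[a]M\subset M$.
\end{defi}

If $a$ is even of arity $d$, an $a$-module is an $A_d$-module. If $a$ is odd, symmetric and of arity $2$, it is an $\FIM$-module. Each $T(E)(n)$ is finite-dimensional, so in both cases $M$ is finitely generated if and only if $M(n)=([a]M)(n)$ for all large $n$.

\section{The hypercohomology algebra}\label{s2}

\begin{conv}
In this section, $(E,\partial)$ is a finite-dimensional complex of weighted $U$-modules. In particular $\partial$ preserves weights. We extend $\partial$ to an odd derivation of $T(E)$.
\end{conv}

\begin{nota}
Let $Z(E)\subset T(E)$ be the subalgebra of $U$-invariant cycles. Let $\HH(E)$ be the species $S\mapsto\HH^*(U,E^{\otimes S})$ of hypercohomology groups, and let
$$\varepsilon : Z(E)\to\HH(E)$$
send an invariant cycle to its class.
\end{nota}

The cup product makes $\HH(E)$ a twisted supercommutative algebra over $H^*(U)$. The map $\varepsilon$ is a morphism of twisted algebras. It preserves degree and weight, and it vanishes on the boundaries of invariant elements.

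\begin{prdef}\label{formal}
Put $H=H^*(E,\partial)$. Suppose that $U$ acts trivially on $H$ and that the edge map $\HH^*(U,E)\to H$ is surjective. A homogeneous section of this map induces an isomorphism of twisted algebras
$$H^*(U)\otimes T(H)\xrightarrow{\ \simeq\ }\HH(E).$$
The spectral sequence $H^r(U,H^b(E^{\otimes n}))\Rightarrow\HH^{r+b}(U,E^{\otimes n})$ degenerates at $E_2$, and its filtration is by the subspaces $H^{\geq r}(U)\otimes H^{\otimes n}$.

We say that the elements of $H^r(U)\otimes T(H)$ have {\em level} $r$.
\end{prdef}

\begin{proof}
Regard $H$ as a complex with zero differential. The section defines a morphism $H\to E$ in the derived category of weighted $U$-modules. It induces the identity on cohomology, so it is an isomorphism. This derived category is symmetric monoidal. We therefore get isomorphisms $H^{\otimes S}\simeq E^{\otimes S}$, natural in $S$ and compatible with products. All the assertions follow on applying $\HH^*(U,-)$.
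\end{proof}

\begin{cor}\label{crit}
Under the same hypotheses, let $a\in Z(E)$ be a homogeneous element such that $\varepsilon(a)$ is zero or of level $0$. If $Y\subset Z(E)$ is a finitely generated $a$-module, then $\varepsilon(Y)\subset H^{\leq r}(U)\otimes T(H)$ for some $r$.
\end{cor}

\begin{proof}
Relabelling and multiplication by $\varepsilon(a)$ preserve the level. So it suffices to choose $r$ large enough for the generators of $Y$.
\end{proof}

\part{The counterexamples}

\section{The categories $\I_d$}\label{s3}

\begin{conv}
In this section $E=W\oplus\kk\theta$. The module $W$ is in degree $0$. The vector $\theta$ is invariant, of degree $1$ and weight $1$. The differential is $\partial x=\theta$, $\partial y=0$.
\end{conv}

The cohomology of $E$ is spanned by the invariant cycle $y$. So Proposition~\ref{formal} applies, and gives $\HH(E)(n)=H^*(U)\,y^n$.

\begin{nota}
Consider the invariant elements
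$$u=u_{12}=x_1y_2-y_1x_2,\qquad v=v_{12}=\partial u=\theta_1y_2-y_1\theta_2 .$$
Define an integer $j$ and an element $h$ by
$$(j,h)=(p-1,\ \theta_1y_2)\ \text{ if $p$ is odd},\qquad (j,h)=(3,\ v)\ \text{ if } p=2.$$
Finally, put $\omega=\partial(u^j)$.
\end{nota}

In both cases $j\geq 2$ is prime to $p$, and $d(p)=2j+2$. The element $h$ is an odd invariant cycle of arity $2$.

\subsection{A non-nilpotent cycle}

The classes $\lambda_i$ and $\mu_i$ of $H^*(U)$ are recalled in Proposition~\ref{ga}.

\begin{pr}\label{cycle}
There is an invariant cycle $z\in[u^{j-1}vh]$ such that $\varepsilon(z)=\gamma\,y^{d(p)}$, where $\gamma\in H^2(U)$ is not nilpotent.
\end{pr}

\begin{proof}
Suppose first that $p$ is odd. The term of degree $c$ of $E^{\otimes 2p}$ is a direct sum of copies of $W^{\otimes(2p-c)}$, with weights shifted by $c$. Since $2(p-c)\leq 2p-c$, Proposition~\ref{sl2}.\,2 shows that its higher $U$-cohomology vanishes in weight $p$. Every class of weight $p$ in $\HH(E)(2p)$ is therefore represented by an invariant cycle.

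Let $z$ represent $\mu_1y^{2p}$. It has degree $2$ and weight $p$, so $z\in[u^{p-2}y^2\theta^2]$ by Proposition~\ref{sl2}.\,3. The identity
$$2\,y_1\theta_2\theta_3=v_{23}\theta_1-v_{12}\theta_3-v_{31}\theta_2$$
shows that $[y\theta^2]\subset[v\theta]$. Hence $z\in[u^{p-2}v\,\theta y]=[u^{j-1}vh]$, and we may take $\gamma=\mu_1$.

Suppose now that $p=2$. Put $X=(x_1x_2y_3+x_1y_2x_3+y_1x_2x_3)\,y_4$. Expanding both sides gives
$$\partial X=u_{14}v_{23}+u_{24}v_{31}+u_{34}v_{12}.$$
So $z_0=\partial X$ is an invariant cycle lying in $[uv]$. The coaction sends $X$ to $X+t^2y_1y_2y_3y_4$. In the total Hochschild complex, the differential of $X$ is thus $z_0+t^2y^4$. It follows that $\varepsilon(z_0)=\lambda_1y^4$. We take $z=z_0^2\in[u^2v^2]$ and $\gamma=\lambda_1^2$.
\end{proof}

\subsection{A finiteness property}

\begin{lm}\label{fin}
For all $k\geq 0$ we have $[u^{(j-1)k+1}v^k]\subset[\omega^ku]$.
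\end{lm}

\begin{proof}
We start with $k=1$. Fix $j+1$ disjoint ordered pairs of indices, numbered $0,\dots,j$. Let $m_i$ be the product with $v$ on the $i$-th pair and $u$ on the others. Since $u$ is even, the Leibniz rule gives
$$\sum_{l\neq i}m_l\in[\omega u]\qquad(0\leq i\leq j).$$
Summing over $i$ shows that $j\sum_l m_l\in[\omega u]$. As $j$ is invertible in $\kk$, the sum $\sum_lm_l$ lies in $[\omega u]$, and hence so does each $m_i$. Thus $[u^jv]\subset[\omega u]$.

For $k\geq 1$ we deduce
$$[u^{(j-1)k+1}v^k]=[u^jv]\,[u^{(j-1)(k-1)}v^{k-1}]\subset[\omega]\,[u^{(j-1)(k-1)+1}v^{k-1}],$$
and the lemma follows by induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thA}}\label{proofA}

Write $d=d(p)+e$ with $e\geq 0$. Consider the two elements of arity $d$
$$g=\omega\,h\,y^e,\qquad m=u^{j-1}v\,h\,y^e.$$
The element $g$ is an even invariant cycle. It satisfies $\varepsilon(g)=0$, because $\omega$ is the boundary of an invariant element. Put
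$$N=\bigoplus_{k\geq 0}[g^km],\qquad Y=N\cap Z(E).$$
Then $N$ is an $A_d$-module generated by $m$, and $Y$ is a submodule of $N$.

Since $j\geq 2$, Lemma~\ref{fin} gives
$$[m^{k+1}]=[u^{(j-1)k+1}v^k]\,[u^{j-2}v\,h^{k+1}y^{e(k+1)}]\subset[g^km].$$
The cycle $zy^e$ given by Proposition~\ref{cycle} lies in $[m]$. So all its positive powers lie in $Y$. But
$$\varepsilon\big((zy^e)^k\big)=\gamma^k\,y^{dk}$$
is non-zero of level $2k$. By Corollary~\ref{crit}, the module $Y$ is not finitely generated. \qed

\section{The category of $\FIM$-modules}\label{s4}

\begin{conv}
In this section $p=3$ and $G=SL(W)$. We put $E=W\oplus W^*$, with $W$ in degree $0$ and $W^*$ in degree $1$. The basis dual to $x,y$ is denoted by $\xi,\eta$.
\end{conv}

\subsection{The modules $K$ and $Y$}

Let $\qq$ be the three-dimensional space of symmetric bilinear forms on $W$. Each $q\in\qq$ is a map $W\to W^*$, and it extends to an odd derivation $\partial_q$ of $T(E)$. Put
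$$\pi_{ij}=x_i\xi_j+y_i\eta_j,\qquad w_{ij}=\pi_{ij}+\pi_{ji}.$$
These elements are odd and $G$-invariant. Since $q$ is symmetric and the odd variables anticommute, $\partial_q\pi_{ij}$ is antisymmetric in $(i,j)$. Hence $\partial_qw=0$.

\begin{nota}
Let $K=\bigoplus_{k\geq 0}[\pi^k]$. Let $Y\subset K$ be the intersection of the kernels of the $\partial_q$, for $q\in\qq$.
\end{nota}

Both are $w$-modules, and therefore $\FIM$-modules. By Proposition~\ref{sl2}.\,4, $K(2k)$ is the space of all $G$-invariants of degree $k$ in $E^{\otimes 2k}$.

\begin{pr}\label{Kfg}
The $\FIM$-module $K$ is generated in arities at most $6$.
\end{pr}

\begin{proof}
Let $k\geq 4$ and $m=\pi_{a_1b_1}\cdots\pi_{a_kb_k}$. We must show that the class $\bar m$ of $m$ in $K/[w]K$ is zero. In this quotient, replacing a factor $\pi_{ab}$ by $\pi_{ba}$ only changes the sign.

Since $\dim W=2$, we have
$$\sum_{\sigma\in\Sigma_3}{\rm sgn}(\sigma)\,\pi_{a_{\sigma 1}b_1}\pi_{a_{\sigma 2}b_2}\pi_{a_{\sigma 3}b_3}=0.$$
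Write the same identity with the roles of the $a_i$ and $b_i$ exchanged. Reorder the three odd factors of each term so that $b_1,b_2,b_3$ appear in order. This cancels the sign of $\sigma$. After reversing each factor we obtain
$$\sum_{\sigma\in\Sigma_3}\pi_{a_{\sigma 1}b_1}\pi_{a_{\sigma 2}b_2}\pi_{a_{\sigma 3}b_3}\equiv 0\pmod{[w]K}.$$

Let $\Sigma_4$ permute $a_1,\dots,a_4$, and let $L$ be the $\Sigma_4$-module generated by $\bar m$. The two identities apply to every translate of $m$. Adding them shows that $1+c+c^2$ annihilates $L$, where $c=(a_1\,a_2\,a_3)$.

The Klein subgroup of $\Sigma_4$ acts semisimply on $L$, and $c$ permutes its three non-trivial characters cyclically. If $\ell$ were an eigenvector for one of these characters, then $\ell$, $c\ell$ and $c^2\ell$ would be linearly independent. So the Klein subgroup acts trivially, and $(a_1\,a_2)(a_3\,a_4)$ fixes $\bar m$.

Reversing the first two factors of $m$ shows in the same way that $(b_1\,b_2)(a_3\,a_4)$ fixes $\bar m$. Hence $(a_1\,a_2)(b_1\,b_2)$ fixes $\bar m$. But this permutation exchanges two odd factors of $m$, so it sends $m$ to $-m$. Thus $\bar m=0$.
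\end{proof}

\subsection{Cohomology at a form of rank one}

Let $q_0$ be the form $x\mapsto\xi$, $y\mapsto 0$, and give $E$ the differential $\partial=\partial_{q_0}$. The group $U\subset G$ acts on $W^*$ by $\xi\mapsto\xi$, $\eta\mapsto\eta-t\xi$. Give $\xi$ weight $1$ and $\eta$ weight $2$. Then $E$ is a complex of weighted $U$-modules, and $Y\subset Z(E)$.

\begin{lm}\label{level}
The complex $E$ satisfies the hypotheses of Proposition~\ref{formal}, and $\varepsilon(w)$ has level $0$.
\end{lm}

\begin{proof}
The cohomology $H$ has basis $y,\eta$, and $U$ acts trivially on it. The class $y$ is an invariant cycle. The only obstruction to lifting $\eta$ to $\HH^1(U,E)$ lies in $H^2(U)_2\,y$, which is zero by Proposition~\ref{ga}.

The element $w$ has degree $1$ and weight $2$. A component of $\varepsilon(w)$ of positive level would thus lie in $H^1(U)_2\,y_1y_2$, which is also zero.
\end{proof}

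\subsection{Extension over the plane of forms}

We now show that $\varepsilon(Y)$ reaches arbitrarily high levels.

Let $\PP$ be the projective plane of lines in $\qq$, and let $Q\subset\PP$ be the conic of forms of rank one. We have $Q\simeq G/B$, where $B\supset U$ is the stabilizer of the point $o=\kk q_0$. For a bounded complex $\mathcal{C}$ of $G$-equivariant coherent sheaves on $\PP$, put
$$\HH^*_G(\mathcal{C})=\HH^*\big(G,R\Gamma(\PP,\mathcal{C})\big).$$
For a complex of equivariant vector bundles on $Q$, this is the hypercohomology of $B$ with coefficients in the fibre at $o$.

\begin{lm}\label{van}
If $l\geq 0$ and $i\geq\max(l,1)$, then $\HH^i_G(W^{\otimes n}\otimes\OO(-l))=0$ for all $n$.
\end{lm}

\begin{proof}
For $l=0$ this is Proposition~\ref{sl2}.\,1. For $l=1,2$ we have $R\Gamma(\PP,\OO(-l))=0$. For $l\geq 3$, tensor the Koszul sequence
$$0\to\OO(-l)\to\qq\otimes\OO(1-l)\to\Lambda^2\qq\otimes\OO(2-l)\to\OO(3-l)\to 0$$
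with $W^{\otimes n}$. The $G$-modules $\qq$ and $\Lambda^2\qq$ are isomorphic to $S^2W$, which is a direct summand of $W^{\otimes 2}$. By induction on $l$, the last three terms have no cohomology in degrees $i$, $i-1$ and $i-2$ respectively. The lemma follows.
\end{proof}

\begin{nota}
Let $\V$ be the tautological complex $W\otimes\OO\to W^*\otimes\OO(1)$ on $\PP$, in degrees $0$ and $1$. For a fixed $k\geq 1$, put
$$\K=\V^{\otimes 2k}\otimes\OO(-k).$$
\end{nota}

The term $\K^c$ is a direct sum of copies of $W^{\otimes 2k}\otimes\OO(c-k)$. The invariant sections of $\K^k$ form the space $K(2k)$. Those killed by the differential form $Y(2k)$.

\begin{lm}\label{surj}
The natural map $Y(2k)\to\HH^k_G(\K)$ is surjective.
\end{lm}

\begin{proof}
Consider the spectral sequence $E_1^{c,i}=\HH^i_G(\K^c)\Rightarrow\HH_G^{c+i}(\K)$. By Lemma~\ref{van}, $E_1^{c,k-c}=0$ for $c<k$. So $\HH^k_G(\K)=E_\infty^{k,0}$. This is a quotient of the kernel of $d_1$ on $E_1^{k,0}$, which is $Y(2k)$.
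\end{proof}

\begin{lm}\label{fibre}
The space $\HH^*_G(\K|_Q)$ is the part of weight $2k$ of $\HH(E)(2k)$. The composite $Y(2k)\to\HH^k_G(\K)\to\HH^k_G(\K|_Q)$ is $\varepsilon$.
\end{lm}

\begin{proof}
As a complex of $U$-modules, the fibre of $\K$ at $o$ is $E^{\otimes 2k}$. The diagonal torus of $B$ acts on $y,x,\xi,\eta$ by the characters $1,-1,1,-1$. It acts on the fibre of $\OO(1)$ by $-2$. So it acts on a vector of weight $m$ by $1-2m$ in the fibre of $\V$, and by $4k-2m$ in the fibre of $\K$.

The $B$-cohomology is the torus-invariant part of the $U$-cohomology, which is therefore the part of weight $m=2k$. The second assertion holds because an element of $Y(2k)$ is a constant section of $\K^k$.
\end{proof}

\begin{lm}\label{split}
For all $b$, the map of cohomology sheaves $\mathcal{H}^b(\K)\to\mathcal{H}^b(\K|_Q)$ is a split monomorphism of equivariant sheaves. Its source is non-zero for $1\leq b\leq 2k$.
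\end{lm}

\begin{proof}
The complex $\K$ is exact outside $Q$. Near a point of $Q$, row and column operations bring the differential of $\V$ to the form ${\rm diag}(1,f)$, where $f$ is a local equation of $Q$.

Let $(D,\delta)$ be the $2k$-th tensor power of the complex $\kk\xrightarrow{1}\kk$. Locally, $\K$ is then homotopy equivalent to $(D\otimes\OO,f\delta)$. Since $D$ is acyclic, the map in the statement is locally the inclusion
$$\ker(\delta|_{D^b})\otimes\OO_Q\hookrightarrow D^b\otimes\OO_Q.$$
It is injective, and its source is non-zero for $1\leq b\leq 2k$.

The equivariant bundle $\mathcal{H}^b(\K|_Q)$ has fibre $[y^{2k-b}\eta^b]\subset H^{\otimes 2k}$ at $o$. The group $B$ acts on this fibre through a single character. So every equivariant subbundle is a direct summand.
\end{proof}

\begin{pr}\label{high}
Let $0\leq r<k$, and suppose that $H^r(U)_{2r}\neq 0$. Then some element of $\varepsilon(Y(2k))$ has a non-zero component of level $r$.
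\end{pr}

\begin{proof}
Compare the spectral sequences
$$E_2^{r,b}(\mathcal{C})=\HH^r_G(\mathcal{H}^b(\mathcal{C}))\Rightarrow\HH_G^{r+b}(\mathcal{C})$$
for $\mathcal{C}=\K$ and $\mathcal{C}=\K|_Q$. By Lemma~\ref{split}, the map between them is injective on $E_2$. The second one degenerates, by Proposition~\ref{formal} and Lemmas~\ref{level} and~\ref{fibre}. Hence the first one degenerates too, and the map is injective on $E_\infty$.

The elements of $[y^{k+r}\eta^{k-r}]$ have weight $2k-2r$. Therefore
$$E_2^{r,k-r}(\K|_Q)=H^r(U)_{2r}\otimes[y^{k+r}\eta^{k-r}].$$
By Lemma~\ref{split}, $E_2^{r,k-r}(\K)$ is the tensor product of $H^r(U)_{2r}$ with a non-zero subspace of $[y^{k+r}\eta^{k-r}]$. So it is non-zero.

Thus some class in $\HH^k_G(\K)$ restricts to a class with a non-zero component of level $r$. By Lemmas~\ref{surj} and~\ref{fibre}, this restriction belongs to $\varepsilon(Y(2k))$.
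\end{proof}

\subsection{Proof of Theorem~\ref{thB}}

Since $p=3$, the class $\mu_1^5\mu_2\in H^*(U)$ has degree $12$ and weight $5\cdot 3+9=24$. It is not nilpotent, so $H^r(U)_{2r}\neq 0$ whenever $12$ divides $r$. By Proposition~\ref{high}, Lemma~\ref{level} and Corollary~\ref{crit}, the $\FIM$-module $Y$ is not finitely generated. It is a submodule of $K$, which is finitely generated by Proposition~\ref{Kfg}. This proves the first assertion.

Now let $d\geq 3$. Adjoin to $E$ an odd vector $\zeta$ and an even vector $s$. The element $g=w\,\zeta\,s^{d-3}$ is even of arity $d$. To a $w$-submodule $M$ of $K$, associate the subspecies
$$M'=\bigoplus_{k\geq 0}M(2k)\,[\zeta^ks^{(d-3)k}]$$
of $T(E\oplus\kk\zeta\oplus\kk s)$. We have $[g]M'=([w]M)'$, and $M'(dk)$ determines $M(2k)$. So $M'$ is an $A_d$-module, and it is finitely generated if and only if $M$ is. The inclusion $Y'\subset K'$ proves the second assertion. \qed

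\begin{rem}
For $p\geq 5$, every generator of $H^*(U)$ other than $\lambda_0$ has weight greater than twice its degree. Only finitely many of the spaces $H^r(U)_{2r}$ are then non-zero. This is why the construction is specific to $p=3$.
\end{rem}

\part{Applications}

\begin{conv}
In this part $d\geq d(p)$, and $A$ is the free twisted commutative algebra on two generators of arity $d$.
\end{conv}

\section{Ideals and Hilbert series}

\begin{proof}[Proof of Corollary~\ref{corC}]
Let $Y\subset N$ be the $A_d$-modules of §\,\ref{proofA}. The square-zero extension $R=A_d\oplus N$ is a twisted commutative algebra generated by $g$ and $m$. So it is a quotient of $A$. Every submodule of $N$ is an ideal of $R$. Since $N$ is not noetherian, $R$ has an infinite strictly increasing chain of ideals, and hence so does $A$.

The set of arities $n$ with $Y(n)\neq([g]Y)(n)$ is infinite. For each subset $\Omega$ of this set,
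$$Y_\Omega=[g]Y+\bigoplus_{n\in\Omega}Y(n)$$
is an ideal of $R$. The dimensions of the spaces $(R/Y_\Omega)(n)$ determine $\Omega$. This gives continuum many Hilbert series, while only countably many series with rational coefficients are D-finite.
\end{proof}

\section{The category $\F$ and unstable algebras}

For a species $M$ and a vector space $V$, put
$$\Phi(M)(V)=\bigoplus_{n\geq 0}M(n)\otimes_{\kk[\Sigma_n]}V^{\otimes n}.$$
The functor $\Phi$ is symmetric monoidal, and $\Phi(A)(V)=S^*(V^{\otimes d}\oplus V^{\otimes d})$. A basis of $V$ defines a multigrading on $\Phi(M)(V)$, natural in $M$. The component which is multilinear in $n$ given basis vectors is $M(n)$.

\begin{proof}[Proof of Corollary~\ref{corD}]
For an ideal $I$ of $A$, let $\widetilde I$ be the image of $\Phi(I)\to\Phi(A)$. It is a graded ideal, and its homogeneous parts are strict polynomial subfunctors. Its multilinear component on $\kk^n$ is $I(n)$. So $I\mapsto\widetilde I$ preserves strict inclusions, and the first assertion follows from Corollary~\ref{corC}.

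For the second assertion, take $\kk=\mathbb{F}_p$. Let $P$ be the unstable submodule of $H^*(\mathbb{C}P^\infty)=\kk[e]$ generated by $e$. It has basis $e,e^p,e^{p^2},\dots$ Let $M$ be the double suspension of $P^{\otimes d}\oplus P^{\otimes d}$. It is concentrated in even degrees. It is finitely generated, because tensor products of finitely generated unstable modules are finitely generated (\cite{Sch}, §\,1.8).

The top Steenrod operation vanishes on $M$. So the quotient $R$ of $S^*(M)$ by the $p$-th powers of the elements of $M$ is an unstable algebra, and it is finitely generated as such. By the theorem of Serre and Cartan, $H^*(K(\mathbb{Z}/p,n))$ is the free unstable algebra on one class of degree $n$. Hence $R$ is a quotient of the cohomology of a finite product of these spaces.

Up to even suspensions of its homogeneous parts, $S^*(M)$ is the unstable module $\Phi(A)(P)$. So each $\widetilde I(P)$ is an ideal stable under the Steenrod algebra. The ideal of $p$-th powers is multigraded and has no multilinear component. Distinct ideals of $A$ therefore have distinct images in $R$, and Corollary~\ref{corC} gives the required chain.
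\end{proof}

\appendix

\section{Rational cohomology of $\mathbb{G}_a$ and $SL_2$}

The first statement is \cite{CPSK}, Theorem 4.1; see also \cite{Jan}, I.4.27.

\begin{pr}\label{ga}
For $i\geq 0$, let $\lambda_i\in H^1(U)$ be the class of the cocycle $t^{p^i}$. It has weight $p^i$.
\begin{enumerate}
\item If $p=2$, then $H^*(U)=\kk[\lambda_0,\lambda_1,\dots]$.
\item If $p$ is odd, then $H^*(U)=\Lambda(\lambda_0,\lambda_1,\dots)\otimes\kk[\mu_1,\mu_2,\dots]$, where $\mu_i$ has degree $2$ and weight $p^i$.
\end{enumerate}
\end{pr}

\begin{pr}\label{sl2}
Let $G=SL(W)$ and $n\geq 0$.
\begin{enumerate}
\item $H^i(G,W^{\otimes n})=0$ for $i>0$.
\item $H^i(U,W^{\otimes n})_b=0$ for $i>0$ and $2b\leq n$.
\item For $0\leq 2b\leq n$, the $U$-invariants of weight $b$ in $W^{\otimes n}$ form the space $[u^by^{n-2b}]$, where $u=x_1y_2-y_1x_2$.
\item The $G$-invariants of $W^{\otimes n}\otimes(W^*)^{\otimes n}={\rm End}(W^{\otimes n})$ are spanned by the permutations of the factors.
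\end{enumerate}
\end{pr}

\begin{proof}
The module $W^{\otimes n}\otimes S^aW$ has a good filtration for all $a\geq 0$ (\cite{Jan}, II.4.21). So it has no higher $G$-cohomology (\cite{Jan}, II.4.13). The case $a=0$ is the first assertion.

The space $H^i(U,W^{\otimes n})_b$ is the eigenspace for the character $n-2b$ of the diagonal torus. For $n-2b\geq 0$, Kempf's vanishing theorem (\cite{Jan}, II.4.5) and the tensor identity identify it with $H^i(G,W^{\otimes n}\otimes S^{n-2b}W)$. This gives the second assertion.

The third assertion is James's kernel intersection theorem for the Specht module of shape $(n-b,b)$ (\cite{Jam}, Corollary 17.18). The fourth is the first fundamental theorem of invariant theory in arbitrary characteristic (\cite{DCP}, Theorem 4.1). The groups $G$ and $GL(W)$ have the same invariants there, since the centre of $GL(W)$ acts trivially.
\end{proof}

\end{document}
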